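\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,array}
\newcommand{\A}{\mathbb A}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\av}{\mathrm{int}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}

\begin{document}
\title{Periods of theta series arising from exceptional groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We prove the period formula conjectured by Ben-Zvi--Sakellaridis--Venkatesh and Mao--Wan--Zhang for the theta series of $\SL_6$, $\Spin_{11}$, $\Spin_{12}$ and $E_7$. It holds over every number field, with an exact constant, and its local factors are Plancherel densities.
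\end{abstract}

\section{Introduction}

Let $k$ be a number field, $\A$ its ring of adeles and $\psi$ a non-trivial character of $\A/k$. We work with a split simply connected group $G$ and a symplectic representation $V$ from the following table. The last two rows are explained below.
\[
\begin{array}{c||c|c|c|c}
G&\SL_6&\Spin_{11}&\Spin_{12}&E_7\\ \hline
V&\wedge^3V_6&V_{32}&V_{32}&V_{56}\\ \hline
\mathfrak h&\mathfrak{sl}_3&\mathfrak{so}_5&\mathfrak{sp}_6&\mathfrak f_4\\ \hline
r&1&2&2&4
\end{array}
\]
The metaplectic cover of $\mathrm{Sp}(V)$ splits over $G$ \cite{KS}. Thus $G(\A)$ acts on the Weil representation $\Omega=\Omega_\psi$, and each $\varphi\in\Omega$ gives a theta series $\Theta_\varphi$ on $[G]=G(k)\backslash G(\A)$. The problem is to compute
\[
\mathcal P(\phi,\varphi)=\int_{[G]}\Theta_\varphi(g)\overline{\phi(g)}\,dg
\]
for automorphic forms $\phi$ in the discrete spectrum.

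The dual group contains a subgroup $\PGL_2(\mathbb C)$ under which $\check{\mathfrak g}=\mathfrak h\oplus(\Ad\otimes J)$. Under the principal $\SL_2$ of $\mathfrak h$ we have $J=\Sym^0\oplus\Sym^{2r}\oplus\Sym^{4r}$. A cuspidal representation $\tau$ of $\GL_2(\A)$, taken up to twist, therefore defines an Arthur parameter for $G$. Write $\check{\mathfrak g}=\bigoplus_j\rho_j\otimes\Sym^{2j}$ and put
\[
\mathcal L(\tau)=\prod_{j\ge0}L(j+1,\tau,\rho_j).
\]
Relative Langlands duality \cite{BZSV}, as formulated in \cite[Conjectures 1.1(2) and 2.3]{MWZ}, predicts that $\mathcal P$ is supported on these parameters. It also predicts that $|\mathcal P|^2$ equals $\mathcal L(\tau)/L(1,\tau,\Ad)^2$, up to zeta values, a global constant and local Plancherel densities.

We prove this formula. More precisely, we attach to every $\tau$ an irreducible $\pi(\tau)\subset L^2([G])$ with the above parameter. Theorem \ref{T:period} states that
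\begin{equation}\label{E:main}
\sum_{\phi}|\mathcal P(\phi,\varphi)|^2=\frac1{|X(\tau)|}\cdot\frac{\mathcal L^\Sigma(\tau)}{\Delta_G^\Sigma\,L^\Sigma(1,\tau,\Ad)^2}\prod_{v\in\Sigma}\alpha_{\tau_v}(\varphi_v,\varphi_v).
\end{equation}
Here $\phi$ runs over an orthonormal basis of $\pi(\tau)$, and $\Sigma$ is a finite set of places outside of which all data are unramified. The group $X(\tau)$ consists of the Hecke characters $\chi$ with $\tau\otimes\chi\cong\tau$, and $\Delta_G=\prod\zeta(d)$, with $d$ running over the degrees of $G$. The middle factor of \eqref{E:main} is
\[
\frac{L^\Sigma(1+r,\tau,\Ad)\,L^\Sigma(1+2r,\tau,\Ad)}{L^\Sigma(1,\tau,\Ad)\,\zeta^\Sigma(2+2r)\,\zeta^\Sigma(2+3r)\,\zeta^\Sigma(2+4r)}.
\]
No local hypothesis is imposed on $\tau$.

In Theorem \ref{T:support} we show that any other discrete representation with a non-zero period is a singular residual representation coming from the Borel subgroup. If $G$ is simply laced, it is trivial or minimal at every finite place. In Theorem \ref{T:plancherel} we show, over every local field, that $\alpha_\tau$ is the Plancherel density of $\Omega$ at $\pi(\tau)$. For simply laced $G$ over a $p$-adic field we obtain the whole Plancherel formula.

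Two things are not proved here. We do not compute the periods of the singular representations, to which the conjectured formula does not apply. For archimedean fields and for $\Spin_{11}$, we do not show that the $\pi(\tau)$ exhaust the local spectrum.

\medskip
Our starting point is the work of Hanzer and Savin \cite{HS}. They found the irreducible quotients of $\Omega$ for simply laced $G$ over a $p$-adic field, and expressed them by means of a Levi subgroup of type $A_1^3$. That Levi subgroup, and the tower leading to it, are basic for us. The real dual pairs behind their argument are studied in \cite{Sa}. Globally, Mao, Wan and Zhang \cite{MWZ}, following Mao and Rallis \cite{MR}, proposed a comparison of relative trace formulas and proved the fundamental lemma and the $p$-adic transfer. Our four pairs are the models in their list in which $G$ is simple. The other two are restrictions of the classical Weil representation of $\SL_2\times\SO_8$. Related results for classical pairs are in \cite{GWan,GWang}. The values $L(5,\tau,\Ad)$ and $L(9,\tau,\Ad)$ also occur in the Petersson norm of the holomorphic lifts to a non-split $E_7$ \cite{KKY}.

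We do not compare trace formulas. In Section \ref{S:tower} we compute one constant term of $\Theta_\varphi$, in the manner of the Rallis tower. Its cuspidal part comes from the theta series on $\SL_2^3/\mu_2^2$, which is treated in Section \ref{S:three}. The local factors are defined in Section \ref{S:local}. The constant term has a single cuspidal exponent, and in Section \ref{S:period} this identifies a spectral component of $\Theta_\varphi$ with a residue of an Eisenstein series. Its norm is found by truncation, as in the work of Jacquet and Rallis \cite{JR} on residual periods. In Section \ref{S:support} we prove that this one constant term detects the whole discrete spectrum of the theta series. Section \ref{S:plancherel} gives the local counterpart, where asymptotics of matrix coefficients replace the constant term.

\medskip
Adelic groups carry Tamagawa measures, but $[H]$ is always given volume one when $H$ is semisimple. Local measures come from Chevalley gauge forms and self-dual measures. Induction is normalized, representations $\tau$ are unitary, and $\varphi$ is finite under a maximal compact subgroup $K$. The set $\Sigma$ contains the archimedean and the dyadic places, and $\zeta^*$ is the residue of $\zeta^\Sigma$ at $1$.

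\section{A tower of theta series}\label{S:tower}

\subsection{The Levi subgroup}
Let $T\subset B$ be a maximal torus and a Borel subgroup, and number the simple roots $\Delta$ as in Bourbaki. For $\Spin_{12}$ we take $V$ of highest weight $\varpi_5$. Let $P=LU$ be the standard parabolic subgroup with $\Delta_L=\{\alpha_2,\alpha_5,\alpha_7\}$ for $E_7$, and $\Delta_L=\{\alpha_1,\alpha_3,\alpha_5\}$ otherwise. It is the only standard parabolic subgroup in its associate class. The connected center $A$ of $L$ has dimension $n=\operatorname{rank}\mathfrak h$, and
\[
S:=L/A\cong\SL_2^3/\mu_2^2 .
\]
Every non-zero weight of $A$ on $V$ is the restriction of a root. Accordingly
\[
V=V_-\oplus V_0\oplus V_+,\qquad V_0=V^A\cong V_2\otimes V_2\otimes V_2 .
\]
For a real coweight $x$ let $d(x)=\sum_\mu\max(\mu(x),0)$, the sum being over the weights of $V$. This is a convex function. The values of $d$ and $2\rho$ on the fundamental coweights are as follows.
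\begin{equation}\label{E:table}
\begin{array}{c||l|l}
G&d&2\rho\\ \hline
\SL_6&5,4,6,4,5&5,8,9,8,5\\
\Spin_{11}&8,8,12,12,15&9,16,21,24,25\\
\Spin_{12}&8,8,12,12,9,6&10,18,24,28,15,15\\
E_7&12,21,24,36,30,20,15&34,49,66,96,75,52,27
\end{array}
\end{equation}
The entries at the roots outside $\Delta_L$ show that
\begin{equation}\label{E:lambda}
\det V_+=2\rho_P-2\lambda,\qquad\text{where }\lambda=\sum_{\alpha\in\Delta\setminus\Delta_L}\varpi_\alpha .
\end{equation}
On the dual side, $\PGL_2(\mathbb C)$ is diagonal in $\check S\subset\check L$. The simple roots of $\mathfrak h$ are the restrictions of the $\alpha^\vee$ with $\alpha\notin\Delta_L$, and $2\lambda$ is the neutral element of its principal $\SL_2$.

Under each root $\SL_2$, the non-trivial part of $V$ is the tensor product of $V_2$ with a split quadratic space of even dimension. Since coroots generate $T$, this torus acts in every $T$-stable Schr\"odinger model by the unitary geometric action, with no quadratic twist. Let $\omega$ be the Weil representation of $S$ attached to $V_0$, normalized in the same way. Locally or adelically, we realize $\Omega$ on $\omega$-valued Schwartz functions on $V_-$. Then
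\begin{equation}\label{E:model}
(l\varphi)(x)=\eta(l)\,\omega(l)\varphi(l^{-1}x)\quad(l\in L),\qquad \eta=\delta_P^{1/2}|\lambda|^{-1}.
\end{equation}
Define two maps from $\Omega$ onto $\omega$ by
\[
\ev(\varphi)=\varphi(0),\qquad \av(\varphi)=\int_{V_-}\varphi(x)\,dx .
\]
The first is $U$-invariant.

\subsection{Convergence}

\begin{lemma}\label{L:L2}
Let $\pi$ be an irreducible subrepresentation of $L^2([G])$. The period converges absolutely for automorphic forms in $\pi$. If $G\ne\SL_6$, then $\Theta_\varphi\in L^2([G])$. If $G=\SL_6$ and $v$ is finite, there is an element $z$ of the Bernstein center of $G(k_v)$ such that $z(\pi_v)=1$ and $\Theta_{z\varphi}\in L^2([G])$ for all $\varphi$.
\end{lemma}

\begin{proof}
An element of a Siegel set has the form $\exp(x)c$, with $x$ dominant and $c$ in a compact set. Use the Schr\"odinger model on a Lagrangian spanned by weights with $\mu(x)\le0$. It gives $|\Theta_\varphi|\le Ce^{d(x)/2}$. By \eqref{E:table} and convexity, $d(x)\le2\rho(x)$. A square-integrable automorphic form is $O(e^{(1-\epsilon)\rho(x)})$ for some $\epsilon>0$ \cite[I.4]{MW3}, so the period converges. If $G\neq\SL_6$ the inequality is strict for $x\ne0$, so $\Theta_\varphi$ is square-integrable.

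For $\SL_6$ we have $d(\varpi_1^\vee+\varpi_5^\vee)=6$, so equality holds only on the rays of $\varpi_1^\vee$ and $\varpi_5^\vee$. No weight of $V$ vanishes on these rays. In a conical neighborhood of either one, the theta series is therefore its zeroth term plus a rapidly decreasing function. The zeroth term is an intertwining map from $\Omega$ to the representation induced from the trivial character of the corresponding maximal parabolic subgroup. That representation has exponents $(2,1,0,0,-1,-2)$. By \cite{MW2} and the Jacquet--Shalika bound, the largest exponent of $\pi_v$ is either $5/2$ or less than $3/2$. So we can choose $z$ that kills both induced representations and acts by $1$ on $\pi_v$.
\end{proof}

When we study a given $\pi$ on $\SL_6$, we replace $\varphi$ by $z\varphi$ without further mention. This does not change the periods on $\pi$. In particular, all our theta series are square-integrable.

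\subsection{The constant term}
Let $\vartheta$ be the theta functional on the adelic $\omega$, and put $\vartheta_\xi(s)=\vartheta(s\xi)$ for $\xi\in\omega$ and $s\in S(\A)$.

\begin{prop}\label{P:constant}
The constant term of $\Theta_\varphi$ along $P$ is
\[
\Theta_{\varphi,P}(g)=\vartheta(\ev(g\varphi))+D(g).
\]
The cuspidal components of $D$ vanish along every standard parabolic subgroup $P'$ with $B\ne P'\subseteq P$. The non-degenerate Whittaker coefficients of $D$ on $L$ vanish as well.
\end{prop}

\begin{proof}
We descend from $G$ to $\SL_2^3$ by the steps $G'\supset G''$ listed below. In each step $G''$ is the derived group of the Levi factor of a maximal parabolic subgroup of $G'$, with radical $U'$. The symplectic representation of $G'$ is graded as $W_{-1}\oplus W_0\oplus W_1$, and $W_0$ is the representation used in the next step. Let $\mathfrak u_1$ be the part of degree one of $\mathrm{Lie}(U')$.
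\[
\begin{array}{c|c|c|c|c}
G'&G''&W_{-1}&W_0&\mathfrak u_1x\\ \hline
E_7&\Spin_{12}&V_{12}&V_{32}&x\cdot V_{32}'\\
\Spin_{12}&\SL_6&V_6&\wedge^3V_6&x\wedge\wedge^2V_6\\
\SL_6&\SL_2\times\SL_4&V_4&V_2\otimes\wedge^2V_4&V_2\otimes(x\wedge V_4)\\
\SL_2\times\SL_4&\SL_2^3&V_2&V_2^{\otimes3}&x\otimes V_2\otimes V_2\\ \hline
\Spin_{11}&\SL_2\times\Spin_7&V_8&V_2\otimes V_8&V_2\otimes(V_7\cdot x)\\
\SL_2\times\Spin_7&\SL_2^3&V_2\otimes V_2&V_2^{\otimes3}&y\otimes V_2\otimes V_2
\end{array}
\]
Here $x\in W_{-1}$ is a highest weight vector, written $y\otimes y'$ in the last row, and the dot is Clifford multiplication. In every row $\mathfrak u_1x$ is a Lagrangian in $W_0$.

The theta series of $G'$ is a sum, over $x\in W_{-1}(k)$, of the theta functional of $W_0$ applied to $(g\varphi)(x)$. On the value at $x$, an element $\exp(u)$ with $u\in\mathfrak u_1$ acts as the element $ux$ of the Heisenberg group of $W_0$. In the second, third and fourth rows $U'$ is abelian and every $x\neq0$ is a highest weight vector. In the other rows the center of $U'$ acts through the invariant quadratic form of $W_{-1}$. Only isotropic $x$ survive its integration, and the non-zero ones are again the highest weight vectors.

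The term $x=0$ is the theta series of $G''$. For a highest weight vector $x$, integration over $[U']$ turns the theta functional into a functional invariant under the Lagrangian $\mathfrak u_1x$. Such a functional is unique up to a scalar. Hence it is invariant under $[R,R](\A)$, where $R\subset G''$ is the stabilizer of the line through $x$. The remaining terms thus form an absolutely convergent series of moderate growth
\begin{equation}\label{E:degenerate}
\sum_{\gamma\in R(k)\backslash G''(k)}h(\gamma g),\qquad h\text{ left invariant under }[R,R](\A).
\end{equation}
By unfolding, \eqref{E:degenerate} is orthogonal to every pseudo-Eisenstein series whose cuspidal datum does not lie on the torus. This proves the first assertion.

By the Bruhat decomposition, \eqref{E:degenerate} can contribute to a non-degenerate Whittaker coefficient on $L$ only if the regular nilpotent orbit of $\mathfrak l$ lies in the closure of the Richardson orbit of $R$. In the first row these orbits are $[2^6]$ and $[3,1^9]$. In the second they are $[2^3]$ and $[2,1^4]$. In the other rows $R$ contains a simple factor of $G''$. So there is no contribution.
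\end{proof}

\section{Three $\SL_2$}\label{S:three}

This section is a form of the results of Shimizu \cite{Sh} and Waldspurger \cite{W}. We include a proof because we need the constant for the group $S$.

Let $F$ be a local field. Realize $\omega$ on Schwartz functions on $M_2(F)$, with the first two factors $\SL_2$ acting by left and right translations. The unipotent subgroup of the third acts by $\psi(b\det x)$. If $G=\SL_6$, we take for the first factor the one attached to $\alpha_3$. The group $\SO_4\subset S$ made of the last two factors contains elements $t_a$, for $a\in F^\times$, with
\[
(t_a\xi)(x)=|a|\,\xi(x\,\mathrm{diag}(a,1)).
\]
Let $\xi_a$ be the restriction of $t_a\xi$ to $\SL_2(F)$.

Let $\tau$ be an irreducible generic unitary representation of $\GL_2(F)$. For an $\SL_2$-summand $\sigma$ of $\tau$ put
\[
\beta_\sigma(\xi,\xi')=\int_{F^\times}\operatorname{tr}\bigl(\sigma(\xi_a)\sigma(\xi'_a)^*\bigr)\frac{da}{|a|},\qquad\beta_\tau=\sum_\sigma\beta_\sigma .
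\]
Equivalently, $\beta_\sigma$ is the character of $\sigma$ evaluated on the function $g\mapsto\langle\xi,g\xi'\rangle$ on the first $\SL_2$. This function is $O(\|g\|^{-2})$, which gives convergence. The second description shows that $\beta_\sigma$ is invariant under $\SL_2\times\SO_4$, and that $S(F)$ permutes the $\beta_\sigma$ transitively.

By the theta correspondence for $\SL_2\times\SO_4$, the quotient of $\omega$ by the radical of $\beta_\tau$ is an irreducible unitary representation $m(\tau)$ of $S(F)$ contained in $\tau\otimes\tau\otimes\tau$. For $p$-adic $F$ it is a mini-theta lift of \cite[\S7]{HS}. Let $\mu$ be the Plancherel measure of $\SL_2(F)$, viewed as a measure on tempered $\tau$ up to twist. Applying the Plancherel formula to the $\xi_a$ gives
\begin{equation}\label{E:plS}
\langle\xi,\xi'\rangle=\int\beta_\tau(\xi,\xi')\,d\mu(\tau).
\end{equation}

Suppose that all data are unramified, so that $\SL_2(\mathcal O)$ has volume $\zeta(2)^{-1}$. If $|a|=q^{-j}$, then $\|\sigma(\xi_a)\|_{HS}^2=\zeta(2)^{-2}q^{-j}|c_j|^2$, where $c_j$ is the $j$-th normalized Hecke eigenvalue. Hence
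\begin{equation}\label{E:RS}
\int_{F^\times}\|\sigma(\xi_a)\|_{HS}^2\,|a|^s\frac{da}{|a|}=\frac{\zeta(1+s)L(1+s,\tau,\Ad)}{\zeta(1)\,\zeta(2)^2\,\zeta(2+2s)} .
\end{equation}

Now let $\tau$ be cuspidal automorphic. Define $\vartheta^\tau_\xi$ by projecting $\vartheta_\xi$, in the variable of the first $\SL_2$, onto the cusp forms in the packet of $\tau$.

\begin{prop}\label{P:base}
The cuspidal components of $\vartheta_\xi$ vanish along all proper parabolic subgroups of $S$ other than the Borel subgroup. The $\vartheta_\xi^\tau$ are cusp forms, and their sum is the cuspidal part of $\vartheta_\xi$. For $\xi=\otimes\xi_v$,
\[
\|\vartheta^\tau_\xi\|^2_{[S]}=\frac1{|X(\tau)|}\cdot\frac{L^\Sigma(1,\tau,\Ad)}{\zeta^\Sigma(2)^3}\prod_{v\in\Sigma}\beta_{\tau_v}(\xi_v,\xi_v).
\]
In particular, $\xi\mapsto\vartheta_\xi^\tau$ realizes $m(\tau)=\otimes m(\tau_v)$ in cusp forms.
\end{prop}

\begin{proof}
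The constant term in the third factor is a sum over singular matrices. As a function on the other two factors, it is a constant plus a series \eqref{E:degenerate} attached to their Borel subgroup. The same holds for each factor, by symmetry. This gives the first two assertions.

The $\psi$-Fourier coefficient of $\vartheta_\xi$ in the third factor, evaluated at $g_1g_2t_a$, is the kernel $\sum_{\gamma\in\SL_2(k)}\xi_a(g_1^{-1}\gamma g_2)$. Let $\sigma$ be an automorphic member of the packet. It has multiplicity one \cite{R}. Let $f$ be the projection of $\vartheta_\xi$ to the corresponding space of cusp forms, as a function on $[\SL_2\times\SO_4]$. The squared $L^2$-norm of its Fourier coefficient over $(g_1,g_2)$ is $\|\sigma(\xi_a)\|^2_{HS}$. The Rankin--Selberg method in the third factor, together with \eqref{E:RS}, gives
\[
\|f\|^2=\lim_{s\to0}\,s\int_{\A^\times}\|\sigma(\xi_a)\|^2_{HS}\,|a|^s\,d^\times a
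=\frac{L^\Sigma(1,\tau,\Ad)}{\zeta^\Sigma(2)^3}\prod_{v\in\Sigma}\beta_{\sigma_v}(\xi_v,\xi_v),
\]
provided that $\sigma$ is unramified outside $\Sigma$. Otherwise $f=0$.

It remains to sum over automorphic $\sigma$ and to average over $S(k)(\SL_2\times\SO_4)(\A)\backslash S(\A)\cong k^\times\A^{\times2}\backslash\A^\times$. The class of $c\in\A^\times$ replaces $\sigma$ by its conjugate under $\mathrm{diag}(c,1)$. The global packet is one $\A^\times$-orbit, and its automorphic members form one $k^\times$-orbit \cite{LL}. So the $c$ that make a given member automorphic form a coset of the annihilator of $X(\tau)$. Every member is therefore counted with weight $|X(\tau)|^{-1}$.
\end{proof}

\section{Local factors}\label{S:local}

Let $F$ and $\tau$ be local, as above, and put $I(\nu)=\Ind_P^G(m(\tau)\otimes|\nu|)$. The representation $I(\lambda)$ is a standard module. This is clear for tempered $\tau$. For a complementary series with parameter $0<s<1$, the exponent is $\lambda+\frac s2\sum_{\alpha\in\Delta_L}\alpha$, which is dominant and regular. Let $\pi(\tau)$ be the Langlands quotient, viewed as a submodule of $I(-\lambda)$.

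Choose $w_0\in G(\mathbb Z)$ representing the longest element of $W(L)=N_G(L)/L$. It exchanges $V_+$ and $V_-$. So there is a unitary operator $\omega(w_0)$ on $\omega$ with
\begin{equation}\label{E:w0}
\omega(w_0)\,\ev(w_0^{-1}\varphi)=\av(\varphi).
\end{equation}
Since $w_0$ normalizes the first $\SL_2$, this operator preserves $\beta_\tau$ and acts on $m(\tau)$. The absolutely convergent integral
\[
Mf(g)=\omega(w_0)\int_Uf(w_0^{-1}ug)\,du
\]
maps $I(\lambda)$ onto $\pi(\tau)$. We also have an invariant sesquilinear pairing between $I(\lambda)$ and $I(-\lambda)$,
\[
(f,f')=\int_U\beta_\tau\bigl(f(w_0^{-1}u),f'(w_0^{-1}u)\bigr)\,du .
\]
Let $\ev_\tau(\varphi)(g)$ be the image of $\ev(g\varphi)$ in $m(\tau)$. By \eqref{E:model}, $\ev_\tau$ is a non-zero intertwining map from $\Omega$ to $I(-\lambda)$. When its image is $\pi(\tau)$ we define
\[
\alpha_\tau(\varphi,\varphi')=(f,\ev_\tau\varphi'),\qquad\text{where }Mf=\ev_\tau\varphi .
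\]
The annihilator of $\pi(\tau)$ is the unique maximal submodule of $I(\lambda)$, which is $\ker M$. So $\alpha_\tau$ is well defined, non-zero and $G$-invariant. We shall see that the condition on the image holds for all local components of cuspidal representations, and for almost all tempered $\tau$.

\section{Computing the period}\label{S:period}

Let $\tau$ be cuspidal automorphic, and realize $m(\tau)$ on $[S]$ as in Proposition \ref{P:base}. Let $\mathfrak X_\tau$ be the cuspidal datum $(L,m(\tau))$. In this section $I(\nu)$ is the adelic induced representation. The pairing $(f,f')$ is the Petersson product on $[S]$, integrated over $P(\A)\backslash G(\A)$. Both $G$ and $L$ have Tamagawa number one. The group $W(L)$ preserves $m(\tau)$.

Write $\nu=\sum_{\alpha\notin\Delta_L}\nu_\alpha\varpi_\alpha$. Let $E(f,\nu)$ be the Eisenstein series and $M(w,\nu)$ the intertwining operators. Put
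\[
E^*f=\lim_{\nu\to\lambda}\prod_\alpha(\nu_\alpha-1)\,E(f,\nu),\qquad M^*=\lim_{\nu\to\lambda}\prod_\alpha(\nu_\alpha-1)\,M(w_0,\nu).
\]
Let $\mathscr R$ be the space of square-integrable automorphic forms $\phi$ with cuspidal datum $\mathfrak X_\tau$ and $\phi_P\in I(-\lambda)$. Such a form is determined by $\phi_P$, so $\mathscr R$ is admissible.

\begin{prop}\label{P:residue}
The limits exist, and $\mathscr R=E^*(I(\lambda))$ is isomorphic to $\pi(\tau):=\otimes\pi(\tau_v)$. We have $(E^*f)_P=M^*f$ and
\begin{equation}\label{E:inner}
\langle E^*f,\phi\rangle=(f,\phi_P)\qquad(\phi\in\mathscr R).
\end{equation}
On vectors that are spherical outside $\Sigma$,
\begin{equation}\label{E:Mstar}
M^*=\frac{(\zeta^*)^n\,L^\Sigma(1,\tau,\Ad)^3}{\mathcal L^\Sigma(\tau)}\bigotimes_{v\in\Sigma}M_v .
\end{equation}
\end{prop}

\begin{proof}
By Poisson summation, the product of the local operators $\omega(w_0)$ preserves $\vartheta$. So it is the action of $w_0$ on the cusp forms in $m(\tau)$, and $M(w_0,\nu)$ factors into the integrals of Section \ref{S:local}. The local integrals converge near $\lambda$.

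By the Gindikin--Karpelevich formula, the places outside $\Sigma$ contribute to $M(w,\nu)$ the factor
\[
\prod_{\gamma>0,\ w\gamma<0}\frac{L^\Sigma(\langle\nu,\gamma\rangle,\tau,\check{\mathfrak g}_\gamma)}{L^\Sigma(1+\langle\nu,\gamma\rangle,\tau,\check{\mathfrak g}_\gamma)},
\]
where $\gamma$ runs over the weights of the connected center of $\check L$ on $\check{\mathfrak g}$. Each $\check{\mathfrak g}_\gamma$ is a sum of copies of $1$ and $\Ad$. If $\gamma$ is simple, it contains $1$ exactly once. Otherwise $\langle\lambda,\gamma\rangle\ge2$. Since $L^\Sigma(s,\tau,\Ad)$ is holomorphic and non-zero for $\mathrm{Re}\,s\ge1$, the only poles near $\lambda$ are simple poles along $\nu_\alpha=1$, for those $\alpha$ with $w\alpha<0$. Only $w_0$ has all $n$ of them. Hence $E^*f$ exists and has constant term $M^*f$. It is square-integrable by Langlands' criterion \cite[I.4]{MW3}.

The eigenspace of $\lambda$ on $\check{\mathfrak g}$ with eigenvalue $i\geq0$ is $\bigoplus_{j\ge i}\rho_j$. So the product for $w_0$ telescopes to the residue of $\prod_{j\geq0}L^\Sigma(1,\tau,\rho_j)/L^\Sigma(j+1,\tau,\rho_j)$. As $\bigoplus_j\rho_j=\check{\mathfrak l}=1^{\oplus n}\oplus\Ad^{\oplus3}$, this is \eqref{E:Mstar}.

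By \cite[Lemma 4.1]{A}, the truncation $\Lambda^YE(f,\nu)$ is a pseudo-Eisenstein series from $P$ when $\mathrm{Re}\,\nu$ is large. Unfolding it against $\phi\in\mathscr R$ gives an identity of meromorphic functions,
\[
\langle\Lambda^YE(f,\nu),\phi\rangle=\sum_{w\in W(L)}\frac{e^{\langle w\nu-\lambda,Y\rangle}}{\prod_{\alpha\notin\Delta_L}\langle w\nu-\lambda,\alpha^\vee\rangle}\,(M(w,\nu)f,\phi_P),
\]
with the pairings computed on $K$. No covolume appears, because the $\varpi_\alpha$ form a basis of the characters of $L$. Put $\nu=(1+\epsilon)\lambda$, multiply by $\epsilon^n$ and take the coefficient of $\epsilon^0$. The term $w=1$ gives $(f,\phi_P)$. Each other term is a polynomial in $Y$ times $e^{\langle w\lambda-\lambda,Y\rangle}$, and tends to $0$ as $Y\to\infty$ along a regular ray. This proves \eqref{E:inner}.

By \eqref{E:inner}, the orthogonal complement of $E^*(I(\lambda))$ in $\mathscr R$ is zero. Thus the constant term identifies $\mathscr R$ with the image of $M^*$, which is $\otimes\pi(\tau_v)$.
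\end{proof}

From now on we identify $\pi(\tau)$ with $\mathscr R$.

\begin{thm}\label{T:period}
For every cuspidal representation $\tau$ of $\GL_2(\A)$, the forms $\alpha_{\tau_v}$ are defined, and \eqref{E:main} holds for all $\varphi=\otimes\varphi_v$. In particular, the period does not vanish on $\pi(\tau)$.
\end{thm}

\begin{proof}
Let $\phi$ be the projection of $\Theta_\varphi$ to $L^2_{\mathfrak X_\tau}([G])$. It is a smooth $K$-finite vector, hence of uniform moderate growth. By Propositions \ref{P:constant} and \ref{P:base},
\[
\phi_P(g)=\vartheta^\tau_{\ev(g\varphi)}(1),\qquad\text{that is,}\qquad\phi_P=\otimes_v\,\ev_{\tau_v}(\varphi_v)\in I(-\lambda).
\]
Since $\phi_P$ determines $\phi$, the function $\phi$ has an infinitesimal character. Hence $\phi\in\mathscr R$, and the left side of \eqref{E:main} is $\|\phi\|^2$. Write $\phi=E^*f$ with $f=\otimes f_v$. Then $M^*f=\phi_P$, so each $\ev_{\tau_v}$ takes values in $\pi(\tau_v)$. By \eqref{E:inner} we have $\|\phi\|^2=(f,\phi_P)$.

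At an unramified place, $G(\mathcal O)$ has volume $\Delta_{G,v}^{-1}$ and $L(\mathcal O)$ has volume $\zeta_v(1)^{-n}\zeta_v(2)^{-3}$. The Tamagawa measure of $L$ includes the factor $(\zeta^*)^{-n}\prod_{v\notin\Sigma}\zeta_v(1)^n$. So, on sections that are spherical outside $\Sigma$,
\[
\int_{P(\A)\backslash G(\A)}=\frac{(\zeta^*)^n\,\zeta^\Sigma(2)^3}{\Delta^\Sigma_G}\prod_{v\in\Sigma}\int_{w_0^{-1}U(k_v)} .
\]
Combining this with Proposition \ref{P:base} and \eqref{E:Mstar}, we get
\[
\|\phi\|^2=\frac{(\zeta^*)^n\zeta^\Sigma(2)^3}{\Delta^\Sigma_G}\cdot\frac{L^\Sigma(1,\tau,\Ad)}{|X(\tau)|\,\zeta^\Sigma(2)^3}\cdot\frac{\mathcal L^\Sigma(\tau)}{(\zeta^*)^nL^\Sigma(1,\tau,\Ad)^3}\prod_{v\in\Sigma}\alpha_{\tau_v}(\varphi_v,\varphi_v),
\]
which is \eqref{E:main}.
\end{proof}

\section{On the support of the period}\label{S:support}

Let $p:V\to\mathfrak g^*\cong\mathfrak g$ be the moment map. The next lemma adapts a familiar lattice model argument for classical dual pairs.

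\begin{lemma}\label{L:moment}
Let $v$ be a finite place of large residual characteristic at which $\psi$ is unramified. Suppose that an irreducible quotient of $\Omega_v$ has a non-zero generalized Whittaker functional attached to a nilpotent $Y\in\mathfrak g(k_v)$. Then a non-zero multiple of $Y$ lies in the closure of $p(V(k_v))$.
\end{lemma}

\begin{proof}
Let $t$ be a uniformizer and $\mathfrak g_j=t^j\mathfrak g(\mathcal O)$. By \cite[\S I]{MW1}, for large $j$ the quotient contains the character $\exp X\mapsto\psi(t^{-2j}\langle Y,X\rangle)$ of $\exp\mathfrak g_j$. Hence so does $\Omega_v$.

In the lattice model for $\Lambda=V(\mathcal O)$, the space $\Omega_v$ is a sum of lines indexed by $x\in V/\Lambda$, and $\exp\mathfrak g_j$ permutes these lines. The line of $x$ is stable under $\exp X$ if and only if $Xx\in\Lambda$. In that case $\exp X$ acts on it by $\psi(\langle p(x),X\rangle)$, for a suitable scaling of $p$. Indeed, the higher terms of the exponential give expressions $\langle X^iXx,Xx\rangle$, which are integral.

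So, for some $x$, the element $t^{-2j}Y-p(x)$ is integral on $\{X\in\mathfrak g_j:Xx\in\Lambda\}$. It therefore lies in $\mathfrak g_{-j}+dp_x(\Lambda)$. As $p$ is quadratic, there is $x'\in x+\Lambda$ with $t^{-2j}Y\in p(x')+\mathfrak g_{-j}$. Hence $Y\in p(t^jx')+\mathfrak g_j$.
\end{proof}

\begin{lemma}\label{L:rational}
Let $Y\in\mathfrak g(k)$ be nilpotent and satisfy the conclusion of Lemma \ref{L:moment} at almost all places. Then $Y$ is $G(k)$-conjugate to an element of $\mathfrak l$.
\end{lemma}

\begin{proof}
Assume first that $G$ is simply laced. Let $\varpi$ be the highest weight of $V$, and let $Q=M_QN$ be the stabilizer of its line. The abelian radical $\mathfrak n$ is a split cubic Jordan algebra. The orbits through the sum of the highest and lowest weight lines are Zariski dense in $V$. So a generic $p(x)$ is conjugate to a multiple of $\varpi$, and $Y$ lies in the closure of the Richardson orbit of $Q$.

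Conjugate $Y$ over $k$ so that its neutral element is dominant. For each orbit in that closure, $Y$ then lies in $\mathfrak n(k)$. Diagonalizing it by $M_Q(k)$, we may assume that it lies in the span of any given Jordan frame of three root vectors. Now $\frac12\sum_{\alpha\in\Delta_L}\alpha$ is a weight of $V$. An element of the Weyl group taking it to $\varpi$ takes $\Delta_L$ to such a frame. This proves the lemma in these cases.

For $\Spin_{11}$, write the split space $V_{12}$ as $V_{11}\oplus ke$. Then $p(x)$ is the compression to $V_{11}$ of an element $X\in\mathfrak{so}_{12}$ whose square is a scalar $c$. For $u\in V_{11}$,
\[
(p(x)u,p(x)u)+c\,(u,u)=-(Xu,e)^2/(e,e).
\]
The scalar $c$ is an eigenvalue of $p(x)^2$, so it tends to $0$ as $p(x)$ tends to a nilpotent element. Hence the quadratic form $(Yu,Yu)$ has rank at most one. Its non-zero values lie in the square class of $-(e,e)$ at almost all places, and so also over $k$. Thus $Y$ has Jordan blocks of size at most two, apart from at most one block of size three whose orthogonal complement is split. By Witt's theorem, $Y$ is conjugate into $\mathfrak l=\mathfrak{gl}_2\oplus\mathfrak{gl}_2\oplus\mathfrak{so}_3$ under $\SO_{11}(k)$. This group is generated by the image of $G(k)$ and its split torus, which normalizes $\mathfrak l$.
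\end{proof}

Let $\mathcal O_L$ be the geometric $G$-orbit of a regular nilpotent element of $\mathfrak l$. Call an automorphic representation \emph{singular} if all its Fourier coefficients attached to $\mathcal O_L$ vanish. For simply laced $G$, these are the coefficients along $N$ of rank three.

We use the following result of Gomez, Gourevitch and Sahi \cite[\S8]{GGS}. Suppose that the orbit of $Y$ is maximal among those supporting a non-zero Fourier coefficient of an automorphic representation. Then the degenerate Whittaker coefficient attached to $(h,Y)$ is non-zero, for every rational semisimple $h$ with $[h,Y]=-2Y$.

\begin{thm}\label{T:support}
Let $\pi$ be an irreducible subrepresentation of $L^2([G])$ with a non-zero period. Then $\pi$ is isomorphic either to some $\pi(\tau)$, or to a singular residual representation with cuspidal datum on $T$. In the second case, if $G$ is simply laced, $\pi_v$ is trivial or minimal at every finite place.
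\end{thm}

\begin{proof}
Regard all cuspidal data on $T$ as a single class $\mathfrak B$. For each class $\mathfrak X$, let $\mathscr H_{\mathfrak X}$ be the closed span of the projections $\Theta_\varphi^{\mathfrak X}$. Replacing $\pi$ by a non-zero projection, we may assume that $\pi\subset\mathscr H_{\mathfrak X}$.

The representation $\pi$ is a quotient of $\Omega$. By the two lemmas, a maximal orbit supporting a Fourier coefficient of $\pi$ contains an element $Y\in\mathfrak l(k)$. Let $h$ be the sum of a neutral element for $Y$ in $\mathfrak l$ and a large multiple of a coweight defining $P$. The coefficient attached to $(h,Y)$ is non-zero, and it factors through the constant term along $P$. Hence $\pi_P\ne0$. If $\pi$ is not singular, we can take $Y$ regular in $\mathfrak l$. Then $\mathcal W(\pi)\neq0$, where $\mathcal W$ is the constant term along $P$ followed by a suitable non-degenerate Whittaker coefficient on $L$.

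Suppose that $\mathfrak X$ is neither $\mathfrak B$ nor some $\mathfrak X_\tau$. By Propositions \ref{P:constant} and \ref{P:base}, the cuspidal components of $\mathscr H_{\mathfrak X}$ vanish along all parabolic subgroups contained in $P$. Then $\pi_P=0$, a contradiction. If $\mathfrak X=\mathfrak X_\tau$, then $\pi=\pi(\tau)$ by the proof of Theorem \ref{T:period}.

Now let $\mathfrak X=\mathfrak B$, and fix a place $v$ at which $\pi$ is unramified. Choose a self-adjoint element $z$ of the Bernstein center of $G(k_v)$ with the following property: the value $z_0=z(\pi_v)$ is taken on $I(-\lambda)$ for only finitely many tempered principal series $\tau_v$, up to twist. Let $e$ be the projection to the $z_0$-eigenspace in $L^2([G])$. On vectors of a fixed level $z$ is bounded. So $e$ is a strong limit of polynomials $p_j(z)$, where the $p_j$ converge boundedly to the indicator function of $z_0$ on a large interval. It follows that
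\[
\mathcal W(e\Theta_\varphi)=\lim_j\mathcal W(\Theta_{p_j(z)\varphi}).
\]

By Proposition \ref{P:constant}, $\mathcal W(\Theta_\varphi)$ is a Whittaker coefficient of $\vartheta_{\ev\varphi}$. By the proof of Proposition \ref{P:base}, this is the Kuznetsov distribution of a Schwartz function on $\SL_2(\A)$. Its spectral expansion is an absolutely convergent sum of cuspidal terms and of integrals over unitary Eisenstein series. Replacing $\varphi$ by $p_j(z)\varphi$ multiplies each term by the value of $p_j(z)$ on the corresponding $I(-\lambda)$.

By the choice of $z$, the integrals tend to zero. The cuspidal terms tend to $\sum_\tau\mathcal W(e\Theta_\varphi^{\mathfrak X_\tau})$. The classes other than $\mathfrak B$ and the $\mathfrak X_\tau$ do not contribute to $\mathcal W$. Hence $\mathcal W(e\Theta_\varphi^{\mathfrak B})=0$ for all $\varphi$. Since $\pi\subset e\mathscr H_{\mathfrak B}$, we get $\mathcal W(\pi)=0$, so $\pi$ is singular.

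Finally, let $G$ be simply laced and let $v$ be any finite place. We argue as in Howe's theory of rank \cite{Ho}. A test function on $N(k_v)$ whose Fourier transform is supported in rank three kills every Fourier coefficient of $\pi$, and so it kills $\pi$. Thus $\pi_v$ has no twisted $N$-coinvariants of rank three. By \cite[Theorem 6.5]{HS}, $\pi_v$ is a quotient of the big theta lift of a generic representation of $\SL_2$. That lift has such coinvariants \cite[proof of Proposition 3.2]{HS}, so it is reducible. By \cite[\S\S2 and 5]{HS}, this happens only if $\pi_v$ is trivial or minimal.
\end{proof}

\section{Plancherel measure}\label{S:plancherel}

Let $F$ be a local field of characteristic zero, and let $\hat\Omega$ be the unitary completion of $\Omega$.

\begin{thm}\label{T:plancherel}
The form $\alpha_\tau$ is defined and positive for $\mu$-almost all $\tau$. There is a decomposition into disjoint representations
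\[
\hat\Omega=\int\pi(\tau)\,d\mu(\tau)\ \oplus\ \hat\Omega',
\]
and the projection of $\varphi$ to the first summand has squared norm $\int\alpha_\tau(\varphi,\varphi)\,d\mu(\tau)$. If $F$ is $p$-adic and $G$ is simply laced, then $\hat\Omega'=0$.
\end{thm}

\begin{proof}
Write $\hat\Omega=\int\pi\otimes\mathcal M_\pi\,d\kappa(\pi)$, with multiplicity spaces $\mathcal M_\pi$, and let $\varphi_\pi$ be the components of $\varphi$. Let $\Phi_\lambda$ be the spherical function with parameter $\lambda$.

We begin with a bound. Matrix coefficients of $\Omega$ are $O(e^{-d(x)/2})$ on $K\exp(x)K$. Four of the weights of $V_0$ add up to $2\rho_L$. Together with \eqref{E:lambda}, this gives $d(x)\ge2(\rho-\lambda)(x)$, so the coefficients are $O(\Phi_\lambda)$. Now use the spectral radius argument of \cite{CHH}. If a compactly supported measure $h$ is dominated by a $K$-biinvariant measure $h'$, then $h$ acts on $\hat\Omega$ with norm at most $\int\Phi_\lambda\,h'$. The same then holds for every $\pi$ in the support of $\kappa$. Therefore
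\begin{equation}\label{E:bound}
|\langle g\varphi_\pi,\varphi'_\pi\rangle|\le C\,\Phi_\lambda(g)\,\|\varphi_\pi\|\,\|\varphi'_\pi\|,
\end{equation}
where $C$ depends only on the $K$-types of $\varphi$ and $\varphi'$. In particular, if $\nu$ is the Langlands exponent of $\pi$, then $\lambda-\nu$ is a non-negative combination of simple roots.

Fix $a\in A$ that contracts $U$. We use Langlands' lemma on asymptotics \cite[IV.4 and XI.2]{BW}. It gives $\Phi_\lambda(a^i)=O(\eta(a^i))$. It also shows that $\eta(la^i)^{-1}\langle la^iu,u'\rangle\to0$ for $l\in L$ and $u,u'\in\pi$, unless $\lambda-\nu$ lies in the span of $\Delta_L$. In that case $\nu=\lambda$, because $\nu$ is dominant. Then $\pi$ has Langlands datum $(P,m,\lambda)$ with $m$ tempered, and
\[
\eta(la^i)^{-1}\langle la^iu,u'\rangle=\langle m(la^i)ju,\bar ju'\rangle+o(1),
\]
where $j$ and $\bar j$ are the leading term maps from $\pi$ to $m$.

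On the other hand, \eqref{E:model} gives
\[
\eta(la^i)^{-1}\langle la^i\varphi,\varphi'\rangle\longrightarrow\langle\omega(l)\ev\varphi,\av\varphi'\rangle .
\]
Take Ces\`aro means in $i$. By \eqref{E:bound}, dominated convergence and \eqref{E:plS},
\[
\int\langle m(l)j\varphi_\pi,\bar j\varphi'_\pi\rangle\,d\kappa(\pi)=\int\beta_\tau(\omega(l)\ev\varphi,\av\varphi')\,d\mu(\tau).
\]
The left integral is over those $\pi$ with $\nu=\lambda$ and $m(a)=1$. Both sides disintegrate the same function on $L$. Central multipliers separate infinitesimal characters, and coefficients of inequivalent irreducible representations are linearly independent. So the integrands agree as measures.

On this part of the spectrum we may thus take $\kappa=\mu$, $m=m(\tau)$ and $\pi=\pi(\tau)$. Moreover $\mathcal M_\pi=\mathbb C$, and $j\varphi_\pi$ is proportional to $\ev_\tau(\varphi)(1)$. By Frobenius reciprocity, $\ev_\tau$ factors through $\pi(\tau)$. Hence $\alpha_\tau$ is defined, and $\langle\varphi_\pi,\varphi'_\pi\rangle=c(\tau)\,\alpha_\tau(\varphi,\varphi')$ for some $c(\tau)$.

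To find $c(\tau)$, let $Mf=\ev_\tau\varphi$ and $f'=\ev_\tau\varphi'$. A change of variables gives
\[
\eta(a^i)^{-1}\alpha_\tau(a^i\varphi,\varphi')=\int_U\beta_\tau\bigl(f(w_0^{-1}u),f'(w_0^{-1}a^iua^{-i})\bigr)\,du .
\]
By Langlands' lemma and \eqref{E:w0}, this tends to
\[
\beta_\tau\bigl(Mf(1),\omega(w_0)f'(w_0^{-1})\bigr)=\beta_\tau(\ev\varphi,\av\varphi').
\]
So $c(\tau)=1$. This proves everything but the last sentence.

Let $F$ be $p$-adic and $G$ simply laced. Almost every $\pi$ is a quotient of $\Omega$, hence the theta lift of a generic representation $\sigma$ of $\SL_2$ \cite[Theorem 6.5]{HS}. If $\sigma$ is tempered, then $\pi$ has Langlands datum $(P,m,\lambda)$ with $m$ trivial on $A$ \cite[Proposition 8.2]{HS}. So it belongs to the part just described.

Otherwise $\pi$ is the irreducible quotient of $\Ind_Q^G(\chi\circ\varpi)$, where $|\chi|=|\cdot|^s$ and $s>0$. It is either the full induced representation, or trivial, or minimal \cite[\S2]{HS}. In each case its Langlands exponent is the dominant conjugate of $s\varpi+\rho_{M_Q}$. But $\rho_{M_Q}$ is conjugate to $\lambda$ and orthogonal to $\varpi$. This exponent is therefore longer than $\lambda$, which contradicts \eqref{E:bound}.
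\end{proof}

Remark: The constants can be checked on the spherical vector. On the unramified spectrum, $d\mu$ is $L(1,\tau,\Ad)$ times the Haar measure of the compact group $\SO_3$. The identity $\int\alpha_\tau\,d\mu=1$ becomes
\[
\int_{\SO_3}L(1+r,\tau,\Ad)\,L(1+2r,\tau,\Ad)=\zeta(2+2r)\,\zeta(2+3r)\,\zeta(2+4r).
\]
This is the Molien series for the invariants of two vectors in three dimensions.

\end{document}
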